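\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Er}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\sump}{\sideset{}{'}\sum}

\title{Many-body reactions of random walks and Smoluchowski's rate equation down to the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walks on $\Z^d$ that react, losing particles, when at least $k$ of them share a site. Whenever $(k-1)d\ge2$ we determine the asymptotic density, constant included, and show that the rescaled configuration converges to a Poisson process. For $k\ge3$ the asymptotic density was known in dimensions $d\ge2k+4$, under monotonicity conditions on the reaction. Our result needs no monotonicity and includes the critical case of three-body reactions on the line. For $3A\to\ell A$ on $\Z$ it proves the renormalization group prediction that the density is asymptotic to $[\sqrt3\log t/(2\pi(3-\ell)t)]^{1/2}$.
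\end{abstract}

\section{Introduction}\label{sec1}

Diffusion-limited reaction models describe particles that move independently until several of them come together. In the reaction $kA\to\ell A$, with $0\le\ell<k$, a group of $k$ particles at one site may be replaced by $\ell$ particles. The basic question is how fast the density $\rho_t$ decays.

The theory that goes back to Smoluchowski \cite{Sm} answers with the rate equation
\[
\dot\rho_t=-\kappa\rho_t^k .
\]
The coefficient $\kappa$ differs from the microscopic rate, because particles that have met tend to meet again. The relative position of $k$ walkers is a random walk in dimension $(k-1)d$, so the critical dimension is $2/(k-1)$ \cite{KMOR}. Above it one expects the rate equation to be asymptotically exact. At the critical dimension $\kappa$ should decay like $1/\log t$. For $3A\to\ell A$ on the line, with unit jump rate, the renormalization group calculation of Lee \cite{Lee} predicts
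\begin{equation}\label{lee}
\rho_t\sim\Big(\frac{\sqrt3}{2\pi(3-\ell)}\,\frac{\log t}{t}\Big)^{1/2},
\end{equation}
whatever the microscopic rate and the initial density. See also Krapivsky \cite{Kr} and the review \cite{THV}.

Most rigorous work treats $k=2$. For instantaneous coalescence and annihilation, the density was found by Bramson and Griffeath \cite{BG} and Arratia \cite{Ar}, using duality with the voter model. Van den Berg and Kesten \cite{BK1,BK2} justified the rate equation directly for random coalescence, first for $d\ge6$ and then for $d\ge3$. Later results include the planar correlation functions \cite{LTZ} and the exact analysis of the ring \cite{PTZ}. For $k\ge3$ the best result we know is that of Stephenson \cite{St}, who extended the method of \cite{BK1} to dimensions $d\ge2k+4$. He assumes that a reaction removes one or two particles, with probabilities satisfying monotonicity conditions. To our knowledge the dimensions $d<2k+4$, and in particular the prediction \eqref{lee}, have remained open.

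We prove that the rate equation is asymptotically exact whenever $(k-1)d\ge2$, for a general reaction rule. The only pair left out is $k=2$, $d=1$, where the limiting configuration is known not to be Poisson \cite{Ar} and the rate equation does not apply.

Our use of a Tanaka-type formula was suggested by the treatment of Brownian coagulation on the circle by Armend\'ariz \cite{Arm}. There the reactions are driven by the collision local time of a pair, and Tanaka's formula trades this local time for a product of smoothed densities. The densities are in turn compared with the heat flow, since coagulation can only lower them. Our hitting estimates use a similar formula for the collision local time of $k$ walkers, with a truncated Green function in place of $|x|$. Related correctors appear in \cite{Sz,HR}. The idea of deriving an effective rate from isolated collisions is taken from \cite{BK1}, and the argument by boxes in Lemma \ref{lem1} is modelled on \cite{BG}.

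The main new difficulty is the lower bound. For $3A\to\emptyset$ there is no monotone coupling, and one extra particle may create a growing number of discrepancies. Moreover, a box of side $\sqrt t$ holds only about $\sqrt{\log t}$ particles, so the errors made on successive time scales are not summable. We deal with this by estimating every error relative to the unknown density, and by showing that a concave functional of the density recovers from such errors.

Section \ref{sec2} describes the model and states the results. Section \ref{sec3} contains the a priori bounds. In Section \ref{sec4} we derive a discrete hydrodynamic equation, and in Section \ref{sec5} we identify its long-time limit.

\section{Notation and results}\label{sec2}

Let $p_s(x)$ be the transition function of the rate-one simple random walk on $\Z^d$, and let $P_s$ denote convolution with $p_s$. We write $B(x,R)$ for a Euclidean ball and $\langle f,\eta\rangle=\sum_xf(x)\eta(x)$. Besides the local central limit theorem we use the standard bounds
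\begin{equation}\label{heat}
p_s(x)\le C(1+s)^{-d/2}e^{-|x|/\sqrt{1+s}},\qquad
\|p_s(\cdot+z)-p_s\|_1\le C|z|/\sqrt s .
\end{equation}
The positive constants $C$ and $c$ depend on the model and may change from line to line.

\subsection{The particle model}

Fix $k\ge2$. A reaction rule consists of nonnegative numbers $r(n,j)$ and $q(n,j)$, $1\le j\le n$. We put $r(n)=\sum_jr(n,j)$ and $q(n)=\sum_jq(n,j)$, and require $q(n)\le1$.

Particles perform independent rate-one simple random walks. A particle at a site holding $n$ particles triggers a reaction of size $j$ at rate $r(n,j)$. A particle whose jump brings the occupation of a site to $n$ triggers one immediately with probability $q(n,j)$. A reaction of size $j$ removes the triggering particle and $j-1$ others, chosen uniformly from the site. The initial occupation numbers are i.i.d., either Poisson or bounded, and not almost surely zero.

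We realize the process as follows. Each particle $a$ has a \emph{free path} $X^a$, defined for all times. Every jump carries a uniform mark $u\in[0,1]$, and the particle also has a unit Poisson process of clock marks $(s,u)\in\R_+^2$. A living particle triggers a reaction at a jump if $u\le q(n)$, and at a clock mark if $u\le r(n)$. Further independent variables attached to the mark determine the size and the victims. Let $\F_t$ be generated by all these data up to time $t$.

Let $\A_t$ be the set of living particles, $\eta_t$ their occupation field, and $\rho_t=\E\eta_t(0)$. The correlation function $\rho^{(m)}_t(x_1,\dots,x_m)$ is the expected number of ordered $m$-tuples of distinct living particles at the given sites, and $\|\rho_t^{(m)}\|$ is its supremum. Ignoring reactions after time $t-s$ and using H\"older's inequality, we get
\begin{equation}\label{dom}
\|\rho^{(m)}_t\|\le\E\big[(P_s\eta_{t-s}(0))^m\big].
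\end{equation}
There is a constant $\Lambda$ such that, at all times, the free paths of all particles have correlation functions bounded by $\Lambda^m$ and satisfy
\begin{equation}\label{free}
\E\prod_a\big(1+f(X^a_t)\big)\le e^{\Lambda\|f\|_1},\qquad f\ge0 .
\end{equation}

To see that the dynamics is well defined, let $\mathcal R$ be the range of a walk during a time $\delta_0$. Choose $\delta_0$ so small that $\Lambda\E[|\mathcal R|(|\mathcal R|-1)e^{\operatorname{diam}\mathcal R}]\le1/2$. Given a time interval of this length, join two sites if some free path visits both, and let $\mathcal C(x)$ be the connected class of $x$. A shortest chain between two sites uses distinct particles, so summing over chains gives
\begin{equation}\label{perc}
\E\sum_{y\in\mathcal C(x)}e^{|y-x|}\le2 .
\end{equation}
Thus every class is finite, and it evolves as a finite system during the interval.

\subsection{Martingales}

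Consider $k$ free paths $\mathbf X$ started from $\bx\in(\Z^d)^k$. We say that they \emph{meet} when all of them are at one site. Let $S$ be the first meeting time and $L_t$ the time spent together up to $t$. Put
\[
G_t(\bx)=\int_0^t\sum_y\prod_{i=1}^kp_s(y-x_i)\,ds,\qquad
h_m(s)=\sum_yp_s(y)^m,\qquad g(t)=\int_0^th_k(s)\,ds .
\]
The counterpart of Tanaka's formula is that $G_{t-s}(\mathbf X_s)+L_s$ is a martingale on $[0,t]$. At a meeting, $G_t$ equals $g(t)$. Stopping at the first meeting after time $s$ therefore gives, for $s<s'$ and $\tau>0$,
\begin{equation}\label{hit}
\frac{G_{s'}(\bx)-G_s(\bx)}{g(s'-s)}\le\Pp_\bx(\text{meeting during }[s,s'])\le\frac{G_{s'+\tau}(\bx)-G_s(\bx)}{g(\tau)} .
\end{equation}
For a translation invariant function of several starting points, let $\sum'$ denote the sum over all the points but one. Since $\sum'G_t=t$,
\begin{equation}\label{cap}
\sump\Pp(\text{meeting during }[s,s+\tau])\le2\tau/g(\tau).
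\end{equation}

Now let $I$ and $I'$ be two sets of $k$ walkers with $|I'\setminus I|=j$, $1\le j\le k-1$, and first meeting times $S_I$, $S_{I'}$. Then
\begin{equation}\label{overlap}
\sump\Pp(S_I\le\tau,\ S_{I'}\le\tau)\le\frac{4\tau}{g(\tau)^2}\int_0^{2\tau}h_{k-j}(s)\,ds .
\end{equation}
Indeed, on $\{S_I\le S_{I'}\le\tau\}$ the local time of $I'$ during $[S_I,S_I+2\tau]$ has conditional mean at least $g(\tau)$, given the past at $S_{I'}$. Sum this local time over the starting points of the $j$ new walkers. Each of them contributes a factor one, and what remains is the time spent together by the $k-j$ shared walkers, which are at one site at time $S_I$. Now apply \eqref{cap} to $I$, and then exchange $I$ and $I'$.

\subsection{Scaling}

Suppose that $k$ particles, far from all others, have just arrived at one site. They react before separating with probability $\alpha$, and the reaction then has mean size $\bar\jmath$, where
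\[
\alpha_j=q(k,j)+(1-q(k))\frac{r(k,j)}{1+r(k)},\qquad\alpha=\sum_j\alpha_j,\qquad\bar\jmath=\frac1\alpha\sum_jj\alpha_j .
\]
The assumptions below ensure that $\alpha>0$. The effective rate, the predicted density, and the predicted number of particles in a diffusive box are
\begin{equation}\label{scales}
\kappa(t)=\frac{\bar\jmath}{k!\,\big[g(t)+\frac{1-\alpha}{k\alpha}\big]},\qquad
\theta(t)=\big[(k-1)\kappa(t)t\big]^{-1/(k-1)},\qquad N(t)=\theta(t)t^{d/2}.
\end{equation}
We omit the argument $t$ when no confusion can arise.

\subsection{Assumptions}

Throughout the paper $\nu:=(k-1)d\ge2$, and the rule satisfies
\begin{subequations}\label{ass}
\begin{align}
&r(n)=q(n)=0\quad\text{for }n<k,\\
&r_*+q_*>0,\quad\text{where }r_*=\inf_{n\ge k}r(n),\ \ q_*=\inf_{n\ge k}q(n),\label{assb}\\
&r(n,j)=q(n,j)=0\quad\text{for }j>J,\text{ for some fixed }J.\label{assc}
\end{align}
\end{subequations}
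The reaction $kA\to\ell A$ in which each $k$-tuple at a site reacts at rate $\lambda$ corresponds to $r(n,k-\ell)=\lambda\binom nk/n$. The instantaneous reaction corresponds to $q(n,k-\ell)=1$ for $n\ge k$. The threshold rules of \cite{BK1,St} are of the form $r=0$, $J\le2$.

We record some elementary consequences. The function $h_k$ is nonincreasing, and
\begin{equation}\label{hasym}
h_k(s)\sim k^{-d/2}(d/2\pi s)^{\nu/2}.
\end{equation}
Hence $N\asymp(\log t)^{1/(k-1)}$ if $\nu=2$, and $N$ grows like a positive power of $t$ if $\nu\ge3$. In both cases $N\le Ct^{d/2}$ and
\begin{equation}\label{logder}
-\frac1{k-1}\le\frac{t\theta'}{\theta}\le0,\qquad \frac{t\theta'}{\theta}\to-\frac1{k-1},\qquad0\le\frac{tN'}{N}\le\frac d2 .
\end{equation}
Define
\[
\epsilon=\epsilon(t)=N^{-1/(10kd)},\qquad K=K(t)=(\log N)^2 .
\]
We write $a\preceq b$ if $a\le C(\log N)^Cb$ for all large $t$. Since $\epsilon\ge ct^{-1/(20k)}$, for large $t$ we have
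\begin{equation}\label{elem}
g(t)\le t^{1/2}\le\epsilon^2t,\qquad g(2t)-g(\epsilon^2t)\le\epsilon g(t),\qquad\|p_{\epsilon^2t}\|_\infty\le\epsilon^3\theta .
\end{equation}
For $\epsilon^2t\le\tau\le t$ it follows that $\theta^{k-1}\tau/g(\tau)\asymp\tau/t$, and \eqref{overlap} yields
\begin{equation}\label{overlap2}
\theta^{k-1+j}\sump\Pp(S_I\le\tau,\ S_{I'}\le\tau)\le
\begin{cases}C(\tau/t)^2,&j=k-1,\\ C\epsilon\,\tau/t,&1\le j\le k-2.\end{cases}
\end{equation}
For the second line, put $m=k-1-j$. Then
\[
\frac{\theta^j}{g(\tau)}\int_0^{2\tau}h_{k-j}(s)\,ds\le\frac{C}{\theta^mt}\int_0^{2t}(1+s)^{-md/2}\,ds .
\]
The right side is at most $C/N$ if $md=1$, and at most $Ct^{-1/(k-1)}\log t$ otherwise. Both bounds are smaller than $\epsilon$.

\subsection{Results}

The first result bounds the correlations in terms of the actual density.

\begin{proposition}\label{prop1}
There are constants $A,C,c$ such that the following hold for large $t$.
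\begin{enumerate}
\item[(a)] $\rho_t\ge\theta N^{-A}$.
\item[(b)] $\E\exp(cP_s\eta_t(0)/\theta)\le C$ for every $s\ge\epsilon^2t$.
\item[(c)] $\rho_{t-\epsilon^{1/4}t}\le4\rho_t$, and $\|\rho_t^{(m)}\|\preceq\theta^{m-1}\rho_t$ for each fixed $m$.
\end{enumerate}
\end{proposition}

The second is a reaction-diffusion equation for a smoothed density. Put
\[
\tau=\epsilon t,\qquad\sigma(t)=\epsilon^{1/2}t,\qquad W_t=P_{\sigma(t)}\eta_t,\qquad Q=P_{\tau+\sigma(t+\tau)-\sigma(t)} .
\]
By \eqref{logder}, $0\le\sigma(t+\tau)-\sigma(t)\le\tau$ for large $t$.

\begin{proposition}\label{prop2}
There are numbers $\tilde\kappa(t)\sim\kappa(t)$ such that, for large $t$,
\begin{equation}\label{hydro}
W_{t+\tau}=Q\big[W_t-\tau\tilde\kappa\,W_t^k\big]+\M+\Er .
\end{equation}
The fields $\M$ and $\Er$ are stationary and $\F_{t+\tau}$-measurable, and
\[
\E[\M\mid\F_t]=0,\qquad\E\M(0)^2\le\epsilon^{11/10}\theta\rho_t,\qquad\E|\Er(0)|\le\epsilon^{11/10}\rho_t .
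\]
\end{proposition}

The main result of the paper is the following.

\begin{theorem}\label{thm}
Assume $(k-1)d\ge2$ and \eqref{ass}. As $t\to\infty$,
\[
\rho_t\sim\Pp(\eta_t(0)>0)\sim\theta(t).
\]
Moreover, the point process $\sum_x\eta_t(x)\delta_{\theta(t)^{1/d}x}$ converges in law to the Poisson process of intensity one on $\R^d$.
\end{theorem}

Inserting \eqref{hasym} in \eqref{scales} makes the constants explicit.

\begin{corollary}
Under the same assumptions,
\[
\rho_t\sim\begin{cases}
\Big(\dfrac{\sqrt3\,\log t}{2\pi\bar\jmath\,t}\Big)^{1/2},&k=3,\ d=1,\\[2ex]
\dfrac{\log t}{\pi\bar\jmath\,t},&k=2,\ d=2,\\[2ex]
\Big(\dfrac{k!\,[g(\infty)+(1-\alpha)/(k\alpha)]}{(k-1)\bar\jmath\,t}\Big)^{1/(k-1)},&(k-1)d\ge3 .
\end{cases}
\]
In particular \eqref{lee} holds.
\end{corollary}

\section{A priori bounds}\label{sec3}

Given $t$, put $R=\sqrt t\,N^{80}$. We compare $\eta$ with two auxiliary systems built from the same paths and marks. The \emph{ball system} at $x$ uses only the particles that start in $B(x,R)$. The \emph{periodic system} uses those that start in a cube of side $\lceil10R\rceil$ centred at $x=0$, and treats two positions as one site if they agree modulo $\lceil10R\rceil$. In either case, $\eta'_s$ counts the living particles according to their positions in $\Z^d$.

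Proposition \ref{prop1} rests on three lemmas, which are proved at the end of the section.

\begin{lemma}\label{lem1}
There are $c_0,C>0$ such that, for all large $s$ and all $f\ge0$ with $\theta(s)\|f\|_1\le c_0$,
\[
\E\prod_{a\in\A_s}\big(1+f(X^a_s)\big)\le C .
\]
The auxiliary systems satisfy this bound with the same constants.
\end{lemma}

\begin{lemma}\label{lem2}
For either auxiliary system and any $M$, we have $\Pp(\eta_t(x)\ne\eta_t'(x))\le t^{-M}$ for large $t$.
\end{lemma}

\begin{lemma}\label{lem3}
There is a constant $A$ such that $\rho_t\ge\theta N^{-A}$ for large $t$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop1}]
Part (a) is Lemma \ref{lem3}. For (b), take $f=c_0p_s/\theta$ in Lemma \ref{lem1}. By \eqref{elem} we have $f\le1$, so $1+f\ge e^{f/2}$.

The quantity $e^{-cK}$ is smaller than any power of $1/N$. So (a) has the following consequence. If $U\ge0$ satisfies $\E e^{cU/\theta}\le C$ and $\E U\le C\rho_t$, then for each $m\ge1$ and large $t$,
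\begin{equation}\label{trunc}
\E[U^m;U>K\theta]\le\epsilon^2\theta^{m-1}\rho_t,\qquad\E U^m\le C_mK^{m-1}\theta^{m-1}\rho_t .
\end{equation}
A particle removed during $(t,t+s]$ belongs to a $k$-subset of $\A_t$ whose free paths meet. By translation invariance and \eqref{cap},
\begin{equation}\label{loss}
\rho_t-\rho_{t+s}\le C\|\rho_t^{(k)}\|\,s/g(s).
\end{equation}
Let $s_0$ be large and $s_{i+1}=(1+K(s_i)^{-2k})s_i$. Applying \eqref{dom} with lag $s_i-s_{i-1}$, and then \eqref{trunc} and \eqref{loss}, we find
\[
\rho_{s_i}-\rho_{s_{i+1}}\le CK(s_i)^{k-1}K(s_i)^{-2k}\rho_{s_{i-1}}\le\tfrac14\rho_{s_{i-1}} .
\]
Thus, once the inequality $\rho_{s_i}\ge\rho_{s_{i-1}}/2$ holds for some $i$, it holds for all later $i$. It does hold for some $i$: otherwise $\rho_{s_i}\le C2^{-i}$, which contradicts (a) because $\log s_i=o(i)$. For $t\in[s_i,s_{i+1})$ we have $t-\epsilon^{1/4}t\ge s_{i-1}$, and the first claim in (c) follows. The second follows from \eqref{dom} with lag $\epsilon^{1/4}t$ and \eqref{trunc}.
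\end{proof}

\begin{proof}[Proof of Lemma \ref{lem1}]
Call a clock mark \emph{lethal} if $u\le r_*$, and a jump mark lethal if $u\le q_*$. A living particle that receives a lethal mark at a site with at least $k$ living particles is removed. This and \eqref{free} are all that we use about the reactions and the initial state, so the proof covers the auxiliary systems.

\emph{Step 1.} We claim that there are $c_1,c_2\in(0,1)$ with the following property for large $\tau$. Take a group of $n=\lceil c_1N(\tau)\rceil$ living particles in a cube of side $\sqrt\tau$. Then at least $Z$ of them are dead a time $\tau$ later, where $Z$ depends only on the paths and marks of the group and $\E Z\ge c_2n$.

Call a $k$-subset of the group \emph{doomed} if, at some time in $[\tau/2,\tau]$ when its free paths are together, one of its members receives a lethal mark. At least one member of a doomed set is dead at time $\tau$. Let $Z$ be the number of doomed sets that intersect no other $k$-subset of the group meeting during $[\tau/2,\tau]$. The sets counted by $Z$ are disjoint.

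By \eqref{hit} and the local central limit theorem, a given set meets during $[\tau/2,3\tau/4]$ with probability at least $c\tau^{1-\nu/2}/g(\tau)\ge cN(\tau)^{-(k-1)}$. By \eqref{assb} it then becomes doomed within a unit of time with probability at least $c$. Indeed, either a lethal clock mark precedes all jumps, or one member jumps away and returns with a lethal mark while the others stay. So the expected number of doomed sets is at least $c\,c_1^{k-1}n$.

At time $\tau/2$ the free paths of the group have correlation functions bounded by $\prod_iw(x_i)$, where $\|w\|_1=n$ and $\|w\|_\infty\le Cc_1\theta(\tau)$. By \eqref{overlap2}, the expected number of intersecting pairs of distinct sets that both meet is at most $Cn(c_1^{2k-2}+\epsilon(\tau))$. The claim follows if $c_1$ is small.

\emph{Step 2.} Fix a large $T$ and $z\in\Z^d$, and put $\phi(x)=e^{-|x-z|/\sqrt T}$. Let $\delta$ and $c_3$ be small constants. We claim that for $\lambda\le c_3/N(T)$, large $s\le T$ and $\tau=\delta s$,
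\begin{equation}\label{rec}
\E\big[e^{\lambda\langle\phi,\eta_s\rangle}\mid\F_{s-\tau}\big]\le\exp\Big\{\big(1-\tfrac{c_2}2\big)\lambda\langle\phi,\eta_{s-\tau}\rangle+C\lambda\theta(\tau)T^{d/2}\Big\}.
\end{equation}
Partition $\Z^d$ into cubes of side $\lfloor\sqrt\tau\rfloor$. In each cube, split the particles alive at time $s-\tau$ into groups of size $n$, leaving fewer than $n$ aside. A group in the cube with corner $y$ contributes to $\langle\phi,\eta_s\rangle$ at most
\[
Y=\min\Big\{n,\ \phi(y)\Big[n-Z+\sum_a\big(e^{|X_s^a-y|/\sqrt T}-1\big)\Big]\Big\},
\]
where the sum runs over the group. Given $\F_{s-\tau}$, these variables are independent, and
\[
\E[Y\mid\F_{s-\tau}]\le(1-c_2+C\sqrt\delta)\,e^{C\sqrt\delta}\sum_a\phi(X^a_{s-\tau}).
\]
Since $N$ is nondecreasing, $\lambda Y\le\lambda n\le2c_3$. Hence $e^{\lambda Y}\le1+(1+2c_3)\lambda Y$, and the groups produce the first term in \eqref{rec}. Each particle left aside contributes a factor at most $e^{C\lambda\phi(y)}$. Together these give the second term, because $n\sum_y\phi(y)\le C\theta(\tau)T^{d/2}$.

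\emph{Step 3.} We may assume that $1-c_2/2\le(1-\delta)^2$. Starting from $\lambda_0=c_3/N(T)$, iterate \eqref{rec} along the times $s_l=(1-\delta)^lT$, with parameters $\lambda_l\le(s_l/T)^2\lambda_0$. By \eqref{logder}, $\theta(\delta s_l)\le C(T/s_l)\theta(T)$, so the additive terms sum to at most $C\lambda_0\theta(T)T^{d/2}=Cc_3$. Stop when $s_l$ falls below a large fixed constant. By \eqref{free}, the remaining expectation is at most $\exp(CT^{-2}\lambda_0T^{d/2})\le C$. Therefore
\[
\E\exp\big(c_3\langle\phi,\eta_T\rangle/N(T)\big)\le C,\qquad\text{uniformly in }z .
\]
Finally let $T=s/2$. Ignoring reactions after time $T$, the expectation in the lemma is at most $\E\exp\langle P_Tf,\eta_T\rangle$. By \eqref{heat} for the time $T$ and the choice $T+1$ of length scale squared, or equivalently after changing the constant in its exponent, we have
\[
P_Tf\le CT^{-d/2}\sum_zf(z)e^{-|\cdot-z|/\sqrt{T+1}} .
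\]
Steps 2 and 3 are unchanged if $\sqrt T$ is replaced by $\sqrt{T+1}$ in the definition of $\phi$. Jensen's inequality with the weights $f(z)/\|f\|_1$ now gives the result, provided $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
Let $H=N^8$, so that $H\ge cN(\log t)^3$ and $R=H^{10}\sqrt t$. Call an event \emph{rare} if its probability is at most $t^Ce^{-c(\log t)^3}$. A union of polynomially many rare events is rare. In the periodic system it is rare that a particle reaches a nontrivial periodic translate of $B(0,2R)$ before time $t$. We may therefore assume that both systems obey the ordinary rules in $B(x,2R)$.

Cut $[0,t]$ into intervals of length $\delta_0$ up to time $H^8$, and thereafter into intervals $[s,s+sH^{-4}]$. The last interval may be shorter. For each interval, join two sites if both are visited by the free path of a particle that is alive, in one of the two systems, at the start of the interval. Each connected class evolves on its own during the interval.

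For intervals of the first kind, \eqref{perc} shows that, outside a rare event, all classes meeting $B(x,R)$ have diameter at most $H$.

For an interval of the second kind, the following two statements hold outside a rare event.
\begin{itemize}
\item Every ball $B(y,\sqrt s)$ with $y\in B(x,R)$ contains at most $H$ living particles of each system at time $s$. This is Lemma \ref{lem1}, with $f$ a small multiple of $1_{B(y,\sqrt s)}/N$.
\item Every free path visiting $B(x,2R)$ during the interval has a range of diameter at most $\sqrt s/(8H)$. Indeed, this threshold is $H/8$ times the diffusive scale of the interval.
\end{itemize}
A shortest chain from $y$ to the complement of $B(y,\sqrt s/2)$ would need at least $4H$ distinct particles, all in $B(y,\sqrt s)$ at time $s$. There are not that many, so the classes meeting $B(x,R)$ have diameter at most $\sqrt t$.

Initially the two systems have the same living particles in $B(x,R)$. In each interval, the radius of the ball on which they agree decreases by at most the diameter of a class. The total decrease is at most $CH^9+CH^4\sqrt t\log t<R$.
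\end{proof}

\begin{proof}[Proof of Lemma \ref{lem3}]
View the periodic system as a process on the torus. We first show that, from any configuration of at most $J$ particles, no reaction occurs during a time $t$ with probability at least $N^{-C}$.

Fix a small $\delta>0$. Call a configuration $s$-\emph{separated} if all pairwise distances are at least $s^{1/2-\delta}$. For any fixed $s_0$, the particles become $s_0$-separated in unit time, without reacting, with probability bounded below. To achieve this, choose a long gap in their first coordinates and move them into it one at a time, the nearest first and farthest, so that each jump lands on an empty site.

Now start from an $s$-separated configuration, with $s_0\le s\le t$, and run the free paths for a time $s'=\min(s^{1+\delta},t)$. The first bound in \eqref{heat} and the upper bound in \eqref{hit} hold on the torus for the times in question. So a given $k$-set meets with probability at most
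\[
\frac{C}{g(s')}\int_0^{2s'}(1+u)^{-\nu/2}\exp\Big(-\frac{s^{1/2-\delta}}{2\sqrt{1+u}}\Big)du\le C\delta+o(1),\qquad s\to\infty .
\]
The final configuration is $s'$-separated with probability $1-O(s^{-\delta d})$. If $\delta$ is small and $s_0$ is large, each such stage succeeds with probability at least $1/2$. At most $C\log\log t\le C\log N$ stages are needed, which proves the claim.

The torus is initially nonempty with probability tending to one. By \eqref{assc}, either more than $J$ particles are alive at time $t$, or there is a stopping time at which their number lies between $1$ and $J$. The strong Markov property shows that the torus is nonempty at time $t$ with probability at least $N^{-C}$. By translation invariance, its origin is occupied with probability at least $cN^{-C}R^{-d}$. Up to the rare event that a particle reaches another periodic image of the origin, this is the probability that $\eta'_t(0)>0$. Since $R^{-d}=\theta N^{-1-80d}$, Lemma \ref{lem2} completes the proof.
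\end{proof}

\section{The hydrodynamic equation}\label{sec4}

In this section $\rho=\rho_t$ and $\sigma=\sigma(t)$. Put $\varsigma=\epsilon^{1/4}t$ and $U=P_\varsigma\eta_{t-\varsigma}(0)$. We need the fact that the density is almost constant on the scale $\sqrt\sigma$.

\begin{lemma}\label{lem4}
Uniformly in $\epsilon^2t\le s\le\sigma$ and $y\in\Z^d$,
\[
\E\big|(P_s\eta_t(y))^k-U^k\big|\preceq\epsilon^{1/8}\big(1+|y|/\sqrt\sigma\big)\theta^{k-1}\rho .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop2}]
It is enough to work at the origin. With $f=p_{\sigma(t+\tau)}$,
\[
W_{t+\tau}(0)=\sum_{a\in\A_t}f(X^a_{t+\tau})-D,\qquad D=\sum_{a\in\A_t\setminus\A_{t+\tau}}f(X^a_{t+\tau}).
\]
Given $\F_t$, the first sum has independent terms and mean $QW_t(0)$. Its expected conditional variance is at most $\|f\|_\infty\rho\le\epsilon^3\theta\rho$. We include its fluctuation in $\M$ and turn to $D$.

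We repeatedly use the following bound. If $F\ge0$ is a functional of the future paths and marks of $m$ particles, the expected sum of $F$ over distinct particles of $\A_t$ is at most $\|\rho_t^{(m)}\|\sum_\bx\E_\bx F$. If $F$ is a translation invariant factor times the value of $f$ at a point of the paths, the sum over $\bx$ reduces to $\sum'$, because $\|f\|_1=1$.

\emph{Step 1: isolated collisions.} For a $k$-set $I\subset\A_t$, let $t+S_I$ and $Y_I$ be the time and place of its first meeting from time $t$ on. Call $I$ \emph{active} if $S_I\le\tau$, and \emph{isolated} if it is active and intersects no other active set. Let $\xi_I$ be the number of its particles that would be removed by time $t+\tau$ if all other particles were deleted at time $t$.

Every removed particle belongs to an active set, and an isolated set evolves as if it were alone. By Proposition \ref{prop1}(c) and \eqref{overlap2}, the active sets that are not isolated have total expected $f$-weight $\preceq\epsilon^2\rho$. In the remaining terms we replace $f(X^a_{t+\tau})$ by $f(Y_I)$. By \eqref{heat}, \eqref{cap} and the strong Markov property at the first meeting, this costs at most
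\[
C\|\rho_t^{(k)}\|\frac{\tau}{g(\tau)}\sqrt{\tau/\sigma}\preceq\epsilon^{5/4}\rho .
\]
Thus $D^*=\sum_{I\text{ isolated}}\xi_If(Y_I)$ satisfies
\begin{equation}\label{Dstar}
\E|D-D^*|\preceq\epsilon^{5/4}\rho,\qquad\E\Big|D^*-\sum_{I\text{ active}}\xi_If(Y_I)\Big|\preceq\epsilon^2\rho .
\end{equation}
Distinct isolated sets are disjoint, so \eqref{cap} also gives
\[
\E(D^*)^2\le C\|f\|_\infty\|\rho_t^{(k)}\|\frac\tau{g(\tau)}+C\|\rho_t^{(2k)}\|\Big(\frac\tau{g(\tau)}\Big)^2\preceq\epsilon^2\theta\rho .
\]
We include $\E[D^*\mid\F_t]-D^*$ in $\M$. This completes the definition of $\M$, and its bound holds. It remains to compute $\E[D^*\mid\F_t]$.

\emph{Step 2: replacement by the local time.} For $k$ particles alone, started from $\bx$, put
\[
\Xi(\bx)=\E_\bx[\xi f(Y);S\le\tau],\qquad
\Gamma(\bx)=\E_\bx\int_0^\tau f(X^1_s)\,dL_s=\int_0^\tau\sum_yf(y)\prod_ip_s(y-x_i)\,ds .
\]
Let $\mu(s)\le k$ be the mean number of particles removed within a time $s$ of an arrival at a common site, counting a possible reaction on arrival. We claim that
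\begin{equation}\label{tanaka}
\sum_\bx\Big|\Xi(\bx)-\frac{\mu(\tau)}{g(\tau)}\Gamma(\bx)\Big|\le C\epsilon^{1/4}\frac\tau{g(\tau)} .
\end{equation}

Apply the strong Markov property at $S$. It gives $\Xi(\bx)=\E_\bx[\mu(\tau-S)f(Y);S\le\tau]$ unless all the $x_i$ coincide. The exceptional points contribute at most $C\le C\epsilon\tau/g(\tau)$ to the sum, by \eqref{elem}. It also gives
\[
\Gamma(\bx)=\E_\bx\Big[\int_0^{\tau-S}\sum_yf(Y+y)p_s(y)^k\,ds;\ S\le\tau\Big].
\]
We have $\sum_y|y|p_s(y)^k\le C\sqrt s\,h_k(s)$. So, by \eqref{heat} and \eqref{cap}, replacing $\Gamma(\bx)$ by $\E_\bx[g(\tau-S)f(Y);S\le\tau]$ produces an error in $\ell^1$ of at most $C\tau\sqrt{\tau/\sigma}=C\epsilon^{1/4}\tau$.

It remains to compare $\mu$ with $g$. For $\epsilon\tau\le s\le\tau$, \eqref{hit} and \eqref{elem} give
\[
0\le\mu(\tau)-\mu(s)\le k\,\frac{g(2\tau)-g(s)}{g(\tau)}\le C\epsilon,\qquad0\le1-\frac{g(s)}{g(\tau)}\le C\epsilon .
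\]
The event $\{\tau-\epsilon\tau<S\le\tau\}$ contributes at most $C\epsilon\tau/g(\tau)$, by \eqref{cap}. This proves \eqref{tanaka}.

Define
\[
\tilde\kappa=\frac{\mu(\tau)}{k!\,g(\tau)},\qquad\Pi_s(y)=\sum_{\substack{a_1,\dots,a_k\in\A_t\\ \text{distinct}}}\prod_ip_s(y-X_t^{a_i}).
\]
From \eqref{Dstar}, \eqref{tanaka} and Proposition \ref{prop1}(c),
\begin{equation}\label{comp}
\E\Big|\E[D^*\mid\F_t]-\tilde\kappa\int_0^\tau\langle f,\Pi_s\rangle\,ds\Big|\preceq\epsilon^{5/4}\rho .
\end{equation}

\emph{Step 3: closing the equation.} Note that $\tau\tilde\kappa\theta^{k-1}\le C\epsilon$. For all $s$ we have $\E\Pi_s(y)+\E U^k\preceq\theta^{k-1}\rho$. For $s\ge\epsilon\tau$, counting the terms with a repeated particle gives
\[
0\le(P_s\eta_t)^k-\Pi_s\le C\|p_s\|_\infty(P_s\eta_t)^{k-1}.
\]
By \eqref{elem} and \eqref{trunc}, the right side has expectation $\preceq\epsilon^3\theta^{k-1}\rho$. Averaging Lemma \ref{lem4} against $f$, we conclude that the integral term in \eqref{comp} equals $\tau\tilde\kappa U^k$ up to an error $\preceq\epsilon^{9/8}\rho$ in $L^1$. The same lemma with $s=\sigma$, averaged against the kernel of $Q$, gives
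\[
\tau\tilde\kappa\,\E\big|Q[W_t^k](0)-U^k\big|\preceq\epsilon^{9/8}\rho .
\]
This proves \eqref{hydro} and the bound on $\Er$.

\emph{Step 4: the rate.} By \eqref{elem}, $g(\tau)\sim g(t)$. If $\nu=2$, then $g(\infty)=\infty$ and the relative motion is recurrent. Hence $\mu(\infty)=\bar\jmath$ and $\tilde\kappa\sim\kappa$.

If $\nu\ge3$, let $\gamma$ be the probability that $k$ walkers who have just separated never meet again. They separate at rate $k$, so $g(\infty)=1/(k\gamma)$. Summing over successive meetings,
\[
\mu(\infty)=\frac{\bar\jmath\alpha}{1-(1-\alpha)(1-\gamma)},\qquad\frac{\mu(\infty)}{g(\infty)}=\frac{\bar\jmath}{g(\infty)+(1-\alpha)/(k\alpha)} .
\]
Again $\tilde\kappa\sim\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem4}]
With $\varphi=p_s(\cdot-y)$, write $P_s\eta_t(y)-U=I_1+I_2-I_3$, where
\begin{gather*}
I_1=\sum_{a\in\A_{t-\varsigma}}\big[\varphi(X^a_t)-P_\varsigma\varphi(X^a_{t-\varsigma})\big],\qquad
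I_2=\langle P_\varsigma\varphi-p_\varsigma,\eta_{t-\varsigma}\rangle,\\
I_3=\sum_{a\in\A_{t-\varsigma}\setminus\A_t}\varphi(X^a_t).
\end{gather*}
Recall that $\rho_{t-\varsigma}\le4\rho$. Conditional independence, \eqref{heat} and \eqref{loss} give, respectively,
\[
\E I_1^2\le C\epsilon^3\theta\rho,\qquad\E|I_2|\le C\epsilon^{1/8}(1+|y|/\sqrt\sigma)\rho,\qquad\E I_3=\rho_{t-\varsigma}-\rho\preceq\epsilon^{1/4}\rho .
\]
Let $V=\max(P_s\eta_t(y),U)$. It satisfies \eqref{trunc}, so the event $\{V>K\theta\}$ contributes at most $\epsilon^2\theta^{k-1}\rho$. On the complement,
\[
\big|(P_s\eta_t(y))^k-U^k\big|\le kV^{k-1}|I_1|+k(K\theta)^{k-1}(|I_2|+I_3).
\]
By the Cauchy--Schwarz inequality, $\E[V^{k-1}|I_1|]\preceq(\theta^{2k-3}\rho)^{1/2}(\epsilon^3\theta\rho)^{1/2}=\epsilon^{3/2}\theta^{k-1}\rho$. The lemma follows.
\end{proof}

\section{Identification of the limit}\label{sec5}

Take $t_0$ large and $t_{i+1}=(1+\epsilon(t_i))t_i$. A subscript $i$ indicates a value at time $t_i$. We have $t_i\to\infty$, $\epsilon_i\downarrow0$ and $\sum\epsilon_i=\infty$. Put
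\[
v_i=W_{t_i}/\theta_i,\qquad\bar\rho_i=\E v_i=\rho_{t_i}/\theta_i .
\]
All fields are stationary, and inside probabilities and expectations they are evaluated at the origin. Dividing \eqref{hydro} by $\theta_{i+1}$ and using \eqref{scales} and \eqref{logder}, we obtain
\begin{equation}\label{scheme}
v_{i+1}=Q_iF_i(v_i)+\M_i+\Er_i,\qquad F_i(v)=v+\epsilon_i(a_iv-b_iv^k).
\end{equation}
Here $a_i,b_i\to1/(k-1)$, the $\M_i$ are martingale differences, and
\begin{equation}\label{errs}
\E\M_i^2+\E|\Er_i|\le C\epsilon_i^{11/10}\bar\rho_i .
\end{equation}
By \eqref{trunc}, these statements remain true if $F_i(v)$ is replaced by $\tilde F_i(v)=F_i(v\wedge K_i)$.

Let $\Phi\colon\R\to\R$ be concave, with a bounded Lipschitz derivative. Taylor's formula around $Q_i\tilde F_i(v_i)$, which is $\F_{t_i}$-measurable, and Jensen's inequality give
\begin{equation}\label{concave}
\Phi(v_{i+1})=\Phi\big(Q_i\tilde F_i(v_i)\big)+\M_i'+\Er_i'\ \ge\ Q_i\Phi\big(\tilde F_i(v_i)\big)+\M_i'+\Er_i' .
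\end{equation}
The terms $\M_i'=\Phi'(Q_i\tilde F_i(v_i))\M_i$ are again martingale differences, and $\M_i'$, $\Er_i'$ satisfy \eqref{errs}.

The equation $\dot v=v-v^k$ has the unwanted equilibrium $0$. The next lemma excludes it.

\begin{lemma}\label{lem5}
$\Pp(v_i<1/25)\to0$ as $i\to\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm}]
By Proposition \ref{prop1}(b), the sequence $\bar\rho_i$ is bounded. Taking expectations in \eqref{scheme} and using $\E v_i^k\ge\bar\rho_i^k$, we get
\[
\bar\rho_{i+1}\le\bar\rho_i+\frac{\epsilon_i}{k-1}(\bar\rho_i-\bar\rho_i^k)+o(\epsilon_i).
\]
Hence $\limsup\bar\rho_i\le1$.

Next apply \eqref{concave} with $\Phi(v)=-(1-v)_+^3$ for $v\ge0$, continued linearly for $v<0$. Put $e_i=\E(1-v_i)_+^3$. Since $\epsilon_iK_i^{2k}\to0$, Taylor's formula and Lemma \ref{lem5} give
\[
e_{i+1}\le e_i-\frac{3\epsilon_i}{k-1}\E\big[(1-v_i)_+^2v_i(1-v_i^{k-1})\big]+o(\epsilon_i)\le\Big(1-\frac{3\epsilon_i}{25(k-1)}\Big)e_i+o(\epsilon_i).
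\]
Thus $e_i\to0$. Together with the upper bound on the mean, this shows that
\begin{equation}\label{LLN}
\E|v_i-1|\to0 .
\end{equation}
As $\rho_t$ is nonincreasing and $t_{i+1}/t_i\to1$, it follows that $\rho_t\sim\theta(t)$. Moreover, by Proposition \ref{prop1}(c),
\[
0\le\rho_t-\Pp(\eta_t(0)>0)\le\rho_t^{(2)}(0,0)=o(\rho_t).
\]

For the Poisson limit, let $\varphi\ge0$ be continuous with compact support, and put $f(x)=1-\exp(-\varphi(\theta(t)^{1/d}x))$. Then $\theta(t)\|f\|_1\to\int(1-e^{-\varphi})$. Let $i$ be the largest index with $t_i+\sigma_i\le t$, so that $t_i/t\to1$. Ignoring the reactions after time $t_i$ changes $\E\prod_{a\in\A_t}(1-f(X_t^a))$ by at most $\|f\|_1(\rho_{t_i}-\rho_t)\to0$, and turns it into
\[
\E\prod_{a\in\A_{t_i}}\big(1-P_{t-t_i}f(X^a_{t_i})\big).
\]
By \eqref{elem}, $\|P_{t-t_i}f\|_\infty\to0$. By \eqref{LLN},
\[
\langle P_{t-t_i}f,\eta_{t_i}\rangle=\theta_i\langle P_{t-t_i-\sigma_i}f,v_i\rangle\longrightarrow\int(1-e^{-\varphi})\qquad\text{in }L^1 .
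\]
So the Laplace functional converges to $\exp(-\int(1-e^{-\varphi}))$, which is that of the Poisson process.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem5}]
Fix a smooth concave function $\Phi$ with $\Phi(v)=v$ for $v\le1/4$ that is constant for $v\ge1/2$. Put $m_i=\E\Phi(v_i)$. We have $\Phi(v)\ge v/(4K_i)$ on $[0,K_i]$, so \eqref{trunc} gives $m_i\le\bar\rho_i\le8K_im_i$. In particular $m_i\ge N_i^{-C}$.

For large $i$ we have $\tilde F_i(v)\ge(1+c\epsilon_i)v$ on $[0,1/2]$, and $\tilde F_i(v)\ge1/2$ for $v\ge1/2$. Hence \eqref{concave} can be written as
\begin{equation}\label{sub}
\Phi(v_{i+1})=Q_i\Phi(v_i)+\mathcal G_i+\M_i'+\Er_i',
\end{equation}
where
\begin{equation}\label{gain}
\mathcal G_i\ge0,\qquad\E\mathcal G_i\ge c\epsilon_i\E[v_i;v_i\le1/5],\qquad\E\M_i'^2+\E|\Er_i'|\le\epsilon_i^{21/20}m_i .
\end{equation}

\emph{Step 1: one window.} Let $\mathcal J_i$ be the set of $j$ with $N_i^{161}\le t_j/t_i\le3N_i^{161}$, and let $i^*=\max\mathcal J_i$. The estimates below hold as $i\to\infty$, uniformly over the indices up to $i^*$. We have
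\[
\sum_{l=i}^{i^*}\epsilon_l^{21/20}\le C\epsilon_i^{1/20}\log N_i\to0 .
\]
Taking expectations in \eqref{sub} therefore gives, for $i\le l\le j\le i^*$,
\begin{equation}\label{mono}
m_j\ge(1-o(1))\Big(m_l+\sum_{l\le l'<j}\E\mathcal G_{l'}\Big).
\end{equation}
Now let $j\in\mathcal J_i$, and iterate \eqref{sub} from $i$ to $j$. The operators $Q_l$ contract the $L^1$ and $L^2$ norms of stationary fields, and the martingale terms are orthogonal. By \eqref{gain} and \eqref{mono},
\[
\Phi(v_j)=P_s\Phi(v_i)+\mathcal G+\M'+\Er',\qquad\mathcal G\ge0,\quad\E\M'=0,\quad\E\M'^2+\E|\Er'|=o(m_j),
\]
where $s\ge t_j-t_i\ge t_iN_i^{161}/2$.

The first term on the right is almost deterministic. Let $R=R(t_i)$, and let $\hat\eta(y)$ be the occupation of $y$ at time $t_i$ in the ball system at $y$. Put
\[
\hat v(x)=\theta_i^{-1}\sum_{|y-x|\le R}p_{\sigma_i}(x-y)\hat\eta(y).
\]
By Lemma \ref{lem2}, \eqref{heat} and the bound $m_i\ge N_i^{-C}$, we have $\E|\Phi(v_i)-\Phi(\hat v)|=o(m_i)$. The values of $\hat v$ at distance greater than $4R$ are independent, and $R^2=t_iN_i^{160}$. Therefore
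\[
\operatorname{Var}P_s\Phi(\hat v)\le C\|p_s\|_\infty R^d\,\E\Phi(\hat v)^2=o(m_i).
\]
Collecting the errors and applying the inequalities of Chebyshev and Markov, we obtain
\begin{equation}\label{window}
\Phi(v_j)=m_i+\mathcal G+\mathcal U,\qquad\E\mathcal G=m_j-m_i+o(m_j),\qquad\Pp(|\mathcal U|>\delta)=o(m_j),
\end{equation}
for each fixed $\delta>0$.

\emph{Step 2: recovery.} Suppose that $m_i\le1/20$, and that $j\in\mathcal J_i$ satisfies $m_j\le1.1\,m_i$. Then $m_j-m_i\le m_j/11$. By \eqref{window},
\[
\Pp(v_j>1/5)\le\Pp(\mathcal G>1/10)+\Pp(|\mathcal U|>1/20)\le\tfrac{10}{11}m_j+o(m_j).
\]
Since $\Phi\le1/2$, for large $i$ this gives
\[
\E[v_j;v_j\le1/5]\ge m_j-\tfrac12\Pp(v_j>1/5)\ge m_j/2 .
\]
Hence either $m_j>1.1\,m_i$ for some $j\in\mathcal J_i$, or $\E\mathcal G_j\ge c\epsilon_jm_i$ for every $j\in\mathcal J_i$. The sum of $\epsilon_j$ over $\mathcal J_i\setminus\{i^*\}$ tends to $\log3$. In both cases \eqref{mono} yields
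\[
m_{i^*}\ge(1+c)\,m_i\qquad\text{whenever }m_i\le1/20\text{ and }i\text{ is large}.
\]
Whatever the value of $m_i$, \eqref{mono} also gives $m_l\ge(1-o(1))m_i$ for $i\le l\le i^*$. Iterating the map $i\mapsto i^*$, we conclude that $\liminf_lm_l\ge1/20$.

\emph{Step 3: conclusion.} The sequence $t_iN_i^{161}$ increases to infinity, with consecutive ratios tending to one. So every large $j$ belongs to some $\mathcal J_i$, and $i\to\infty$ with $j$. By \eqref{window},
\[
v_j\ge\Phi(v_j)\ge m_i+\mathcal U .
\]
Here $\liminf m_i\ge1/20$ and $\mathcal U\to0$ in probability, which proves the lemma.
\end{proof}

\end{document}
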